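\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\xs}{\xi_{std}}

\title{A braided link is universal if and only if it has positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_\beta$ be the transverse link in $(S^3,\xs)$ formed by the closure of a braid $\beta$ and its axis. We prove that every contact $3$-manifold is a contact covering branched along $L_\beta$ if and only if $\beta$ has positive entropy. In particular, every hyperbolic braided link is universal, both topologically and as a transverse link. As an application, the pretzel knots $P(-2,3,6s+3)$, $s\geq 1$, have universal transverse representatives with three strands.
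\end{abstract}

\maketitle

\section{Introduction}

A link in $S^3$ is \emph{universal} if every closed orientable $3$-manifold covers $S^3$ with branching along it. The first example is due to W. Thurston \cite{Thurston}. Soon afterwards Hilden, Lozano and Montesinos found universal knots \cite{HLM83} and proved that all hyperbolic two-bridge links are universal \cite{HLM85}. Other examples were found among chains, pretzel links and Montesinos knots \cite{Uchida1,Uchida2,NR}. A link whose exterior is a graph manifold is never universal. The basic question is whether this is the only obstruction, and in particular whether every hyperbolic link is universal.

A contact structure lifts to any covering branched along a transverse link \cite{Gonzalo,Geiges,ON}, and E. Giroux \cite{Giroux} showed that every contact $3$-manifold is obtained from $(S^3,\xs)$ in this way. A transverse link is \emph{universal} if it serves as branching set for all of them. This is strictly stronger than topological universality: M. Casey \cite{Casey} excluded the figure-eight knot, and S. Zapata \cite{Zapata} excluded infinitely many hyperbolic twist knots.

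R. Casals and J. Etnyre \cite{CE} constructed a universal transverse link with four components. They asked for a connected one, and for conditions under which a topologically universal link has a universal transverse representative. J. Rodr\'iguez-Viorato \cite{RV} answered the first question with an algorithm that produces a knot with a very large number of crossings. The problem of finding a manageable knot is recorded in \cite{Zapata}.

In this paper we decide universality, in both categories, for all braided links. The \emph{braided link} of a braid $\beta$ is the transverse link $L_\beta=\hat\beta\cup A$, where $\hat\beta$ is the closure and $A$ is the axis. Recall that $\beta$ has \emph{positive entropy} when its Nielsen--Thurston decomposition has a pseudo-Anosov piece. Equivalently, the exterior of $L_\beta$ is not a graph manifold.

\begin{thm}\label{thm:main}
For any braid $\beta$ the following are equivalent.
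\begin{enumerate}
\item $L_\beta$ is a universal transverse link.
\item $L_\beta$ is topologically universal.
\item $\beta$ has positive entropy.
\end{enumerate}
\end{thm}

\begin{proof}
Every closed oriented $3$-manifold carries a contact structure \cite{Martinet}, so (1) implies (2). If $\beta$ has zero entropy, every covering branched along $L_\beta$ is a Dehn filling of a graph manifold. Its simplicial volume vanishes \cite{Soma}, so it is not hyperbolic. Hence (2) implies (3).

Assume (3), and let $(M,\xi)$ be a contact $3$-manifold. By \cite{Giroux} and \cite{Bennequin}, it is a contact covering branched along some closed braid $\hat\gamma$. Theorem \ref{thm:belyi} below finds $\gamma$ inside a lift of a power of $\beta$. Lemma \ref{lem:transfer} then shows that $(M,\xi)$ is a contact covering branched along $L_\beta$.
\end{proof}

So everything rests on the following statement about braids, which is reminiscent of Belyi's theorem \cite{Belyi}.

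\begin{thm}\label{thm:belyi}
Let $\beta$ be a braid of positive entropy and let $\gamma$ be any braid. There is a branched covering of the disk by a disk under which some power of $\beta$ lifts to a braid having a conjugate of $\gamma$ as a sub-braid.
\end{thm}

As far as we know, the implication from (3) to (2) is new even without contact structures. No positivity is required of $\beta$. For example, $\beta=\sigma_1\sigma_2^{-1}$ gives a universal transverse link in the six-crossing link type $6^2_2$. The theorem also applies to knots and links that contain no axis.

\begin{cor}\label{cor:pretzel}
For every $s\geq1$, the closure of $(\sigma_1\sigma_2)^4\sigma_1^{6s}$ is a universal transverse knot. Its knot type is the pretzel knot $P(-2,3,6s+3)$.
\end{cor}

Three is the least possible number of strands, since closed $2$-braids are torus links.

\begin{cor}\label{cor:powers}
If $\beta$ has positive entropy, there is $k_0\geq 1$ such that the closure of $\beta^k$ is a universal transverse link for every positive multiple $k$ of $k_0$.
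\end{cor}

This applies to the alternating closures of $(\sigma_1\sigma_2^{-1})^k$, although for $k=2$ we get the knot excluded by Casey. The last corollary extends the two-bridge theorem of \cite{HLM85}.

\begin{cor}\label{cor:spherical}
A hyperbolic link whose double branched covering has finite fundamental group is topologically universal.
\end{cor}

We do not decide whether every hyperbolic knot is universal. Our coverings in general branch along the axis, and that question remains open.

The plan of looking for a prescribed link in the preimage of the branching set goes back to \cite{HLM83,HLM85}. We take from \cite{RV} the idea of doing it with sub-braids and coverings of the disk by a disk. In that paper the braid downstairs is built to fit the covering. Here it is given, and only the covering can be chosen. We do not use the universal links of \cite{CE,RV}.

The sections are arranged as follows. Section \ref{sec:contact} passes from contact coverings to lifts of braids. In Section \ref{sec:gears} we draw coverings of the disk as trains of gears, and use them to prove Theorem \ref{thm:belyi} for $\beta=\sigma_1^2\sigma_2^{-2}$. Section \ref{sec:entropy} reduces the general case to this one in four steps. The first step depends on the fact that linking numbers in coverings detect positive entropy, which is proved in Subsection \ref{sec:tame}. The corollaries are proved in Section \ref{sec:examples}.

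\section{From contact coverings to braids}\label{sec:contact}

Contact $3$-manifolds are closed, connected and oriented, and contact structures are positive and co-oriented. As in \cite{CE,RV}, a covering is \emph{branched along} $L$ if its branching set is contained in $L$.

\subsection{Braids and transverse links}

We write $\xs=\ker\alpha$ on $S^3\subset\mathbb C^2$, where $\alpha=r_1^2d\theta_1+r_2^2d\theta_2$. It is supported by the open book with binding $A=\{z_1=0\}$ and disk pages $\theta_1=\text{const}$. A closed braid becomes transverse to $\xs$ when it is pushed towards the circle $\{z_2=0\}$. The transverse types of $\hat\beta$ and $L_\beta$ depend only on the conjugacy class of $\beta$. Every transverse link is a closed braid \cite{Bennequin}, and positive stabilization does not change the transverse type of the closure \cite{OS}.

We regard a braid both as a motion of points in a disk $D$ and as a mapping class of $D$, fixed on $\partial D$, that preserves a finite set $P$ of marked points. Words are read from left to right, $\sigma_i$ is a counterclockwise half-twist, and $\Delta^2$ is the full twist. A \emph{sub-braid} is obtained by keeping an invariant subset of $P$ and forgetting the other strands. For strands $p,q$ of a pure braid, $\lk(p,q)$ is the winding number of their difference.

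A loop $w$ based at a marked point $x$, and avoiding the other marked points, defines a pure braid in which only $x$ moves. We denote this braid by $w$ too. See \cite{FM} for the standard facts on mapping classes that we use.

\subsection{Disk coverings}

A \emph{disk covering} is a branched covering $\phi:\tilde D\to D$, with branch points in $P$, such that $\tilde D$ is a disk. A branched covering of $D$ is given by an action of the standard generators $a_i$ of $\pi_1(D-P)$ on the set of sheets. Its total space retracts onto the bipartite graph that joins each sheet to the cycles of the $a_i$ containing it. So we have a disk covering exactly when this graph is a tree.

A braid \emph{lifts} if it is covered by a homeomorphism of $\tilde D$ that fixes $\partial\tilde D$. The lift is a braid with marked points $\phi^{-1}(P)$. Some power of any braid lifts, because $\pi_1(D-P)$ has finitely many subgroups of a given index. We will use three examples.
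\begin{itemize}
\item If $\phi$ has degree $d$, then $\Delta^{2d}$ lifts to $\Delta^2$.
\item If $x$ is not a branch point, a loop $w$ at $x$ lifts to the motion in which the preimages of $x$ follow the lifts of $w$.
\item If a strand is held at $0$, the \emph{$k$-fold cyclic covering at that strand} is $z\mapsto z^k$. The lift consists of all the $k$-th roots of the strands.
\end{itemize}

\begin{defn}
A braid $\gamma$ is a \emph{direct descendant} of $\beta$ if it is conjugate to a sub-braid of a lift of $\beta$ under a disk covering. It is a \emph{descendant} of $\beta$ if it is a direct descendant of $\beta^N$ for some $N\geq1$.
\end{defn}

Disk coverings can be composed, so both relations are transitive. Theorem \ref{thm:belyi} says that every braid is a descendant of every braid of positive entropy.

\subsection{Open book branch coverings}

If $p:M\to S^3$ is branched along $L_\beta$, the preimages of the pages form an open book of $M$. The next lemma is in \cite{Casey} for coverings that do not branch along the axis.

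\begin{lem}\label{lem:support}
The lifted open book supports the lifted contact structure.
\end{lem}

\begin{proof}
Take polar coordinates $(r,\vartheta)$ on disks normal to each ramification curve. Over $\hat\beta$ we take these disks inside the pages, and over $A$ we take $\vartheta$ to be the angle of the page. The lifted contact structure is defined by adding terms $\varepsilon\chi(r)r^2d\vartheta$ to $p^*\alpha$, where $\chi$ is a cutoff function equal to $1$ near $0$ and $\varepsilon>0$ is small \cite{Geiges,ON}.

The resulting form is positive on the binding. On the open pages $p^*d\alpha$ is positive, except at the ramification points. Near those points the differential of the added term is positive. The terms added over $A$ have zero differential on the pages. So for small $\varepsilon$ the differential of the form is positive on every page.
\end{proof}

\begin{lem}\label{lem:transfer}
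Let $\gamma$ be a descendant of $\beta$. Every contact covering of $(S^3,\xs)$ branched along $\hat\gamma$ is also a contact covering branched along $L_\beta$. If $\gamma$ is a direct descendant, it is a contact covering branched along $\hat\beta$.
\end{lem}

\begin{proof}
Suppose that $\beta^N$ lifts under $\phi$ to a braid containing $\gamma$. The $N$-fold cyclic covering along $A$ pulls $\hat\beta$ back to the closure of $\beta^N$. Compose it with the covering that is $\phi$ on each page. We get a map $p:S^3\to S^3$ that sends disk pages to disk pages and is branched along $L_\beta$, or only along $\hat\beta$ if $N=1$. After a diffeomorphism preserving the pages, $p^{-1}(\hat\beta)$ contains $\hat\gamma$.

Let $q:M\to S^3$ be branched along $\hat\gamma$. Then $p\circ q$ has its branching set in the required link, and it induces the same open book on $M$ as $q$. By Lemma \ref{lem:support} this open book supports both lifted contact structures, so they are isotopic \cite{Giroux}.
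\end{proof}

\begin{rem}
In Theorem \ref{thm:main} we can make every component of $L_\beta$ a true branching component. It is enough to replace $\beta$ first by the lift of a power $\beta^N$, $N\geq2$, under a disk covering ramified over every marked point. This lift still has positive entropy.
\end{rem}

\section{Description with gears}\label{sec:gears}

In $B_3$ put $a=\sigma_1^2$ and $b=\sigma_2^2$. These are the loops of the middle strand $x$ around the left strand $p_a$ and the right strand $p_b$. In this section we prove the following.

\begin{prop}\label{prop:gears}
For every braid $\gamma$ there is $N_0$ such that $\gamma$ is a direct descendant of $(ab^{-1})^N$ for all $N\geq N_0$.
\end{prop}

\subsection{Gear trains}

A \emph{gear train} is a finite family of round disks in the plane, the \emph{gears}, with disjoint interiors and whose tangency graph is a tree. The gears are colored black and white, with tangent gears of different colors. Each gear has finitely many marked boundary points, its \emph{teeth}, which include its tangency points.

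Let $a$ send each tooth of a black gear to the next one counterclockwise, and fix the teeth that are on no black gear. Let $b$ do the same for the white gears. This defines a disk covering branched over $p_a$ and $p_b$, whose degree $d$ is the number of teeth. If we draw $a$ and $b$ as two circles tangent at $x$, the gears are the ramified preimages of the disks that they bound, and the teeth are the preimages of $x$. This is the usual description of a polynomial with two critical values by a plane tree \cite{LZ}.

In the lift of $ab^{-1}$, first all the black gears turn one step counterclockwise, and then all the white gears turn one step clockwise. Each of the two moves takes time $1/2$. A tooth that is not on a turning gear makes a small loop around no other tooth, and we regard it as resting.

A tooth therefore runs counterclockwise along black gears and clockwise along white ones, changing gear at each tangency point. By induction on the number of gears, it covers the boundaries of all the gears and closes up at time $d$. We call its trajectory $\Gamma:\R/d\Z\to\mathbb C$ the \emph{track}.

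Fix $n\geq2$ and put $s_i=2^i$. For a train with $d>2^n$, the \emph{convoy} consists of the $n$ teeth with trajectories $\Gamma(t-s_i)$, $1\leq i\leq n$. We call them \emph{cars}. Over the time interval $[0,d]$ they trace a pure braid, which is a direct descendant of $(ab^{-1})^d$.

\subsection{Passing a small gear}

For $i<j$ let
\[
R_{ij}=\sigma_i\cdots\sigma_{j-2}\,\sigma_{j-1}^2\,\sigma_{j-2}\cdots\sigma_i ,
\]
and let $R_{ii}=1$. In this braid the strand $i$ goes once counterclockwise around the strands $i+1,\dots,j$. The $R_{ij}$ generate the pure braid group, since the elements $R_{i,j-1}^{-1}R_{ij}$ are Artin's generators. Given an integer $L\geq2$, let $j(i)$ be the largest $j\leq n$ with $s_j-s_i<L$, and put
\[
c_L^{\pm}=R_{1,j(1)}^{\pm1}\,R_{2,j(2)}^{\pm1}\cdots R_{n,j(n)}^{\pm1}.
\]

Consider a piece of track that we straighten to the real axis, travelled from right to left. A gear with $L$ teeth and no other neighbor touches it at $0$. This gear lies below the axis if it is black, and above if it is white. Before and after passing it, the cars are on the axis in the order $1,\dots,n$, so their motion defines a pure braid.

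\begin{lem}\label{lem:pass}
This braid is $c_L^+$ for a black gear and $c_L^-$ for a white gear.
\end{lem}

\begin{proof}
Suppose that the gear is black. Each car spends time $L-1/2$ on it. So when the car $i$ leaves, the other cars on the gear are $i+1,\dots,j(i)$.

The motions along the track that keep the cars in order, and have the given entry and exit times, form a convex set and have no collisions. They all give the same braid, so we may choose one. Let each car stay far to the right until just before it enters. It then waits on the upper left quarter of the gear until just before its exit time. At that moment it goes around the gear and moves far to the left.

An entering car makes no crossing in the projection to the axis. The exiting car $i$ passes below the waiting cars from left to right, and then above them from right to left. This contributes $R_{i,j(i)}$, and the cars exit in the order $1,\dots,n$.

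The white case is the reflection of the black one in the axis. It replaces each $\sigma_i$ by $\sigma_i^{-1}$, and hence the palindrome $R_{ij}$ by its inverse.
\end{proof}

\begin{lem}\label{lem:monoid}
Every pure braid with $n$ strands is a product of braids $c_L^{+}$ and $c_L^-$, without using inverses.
\end{lem}

\begin{proof}
The differences $s_j-s_i$, for $i<j$, are all distinct. We show by induction on $s_j-s_i$ that $R_{ij}$ and $R_{ij}^{-1}$ are in the monoid generated by the $c_L^\pm$. Take $L=s_j-s_i+1$. Then $R_{ij}^{\pm1}$ is a factor of $c_L^\pm$, and every other nontrivial factor has a smaller difference. By induction the inverses of those factors are in the monoid, and so is $R_{ij}^{\pm1}$.
\end{proof}

\subsection{Constructing any braid as a sub-braid}

\begin{proof}[Proof of Proposition \ref{prop:gears}]
Suppose first that $\gamma$ is pure, and write $\gamma=c_{L_1}^{\epsilon_1}\cdots c_{L_r}^{\epsilon_r}$. Place $2r$ large gears in a row, with alternating colors and with more than $2^{n+2}$ teeth on each half-circle. Their track, which we call the \emph{skeleton}, goes out along one half of each gear and returns along the other half.

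The skeleton is a $C^1$ immersed curve. Its turning number is $0$, since there are as many black gears as white ones. Every arc of it with at most $2^{n+1}$ teeth is embedded. So a convoy that goes once around the skeleton can be shrunk, without collisions, to a very short one. Its braid is therefore $\Delta^2$ raised to the turning number, which is trivial.

For each $j$, attach a small gear with $L_j$ teeth to one of the large gears $2j-1$ and $2j$. We choose the large gear so that the small one is black when $\epsilon_j=+$ and white when $\epsilon_j=-$. We attach it at the middle tooth of the outward half. The convoy now passes the small gears one at a time, in the order $1,\dots,r$.

Between two passages the convoy lies on an embedded arc of the skeleton. Let $\sigma_i$ be the half-twist along the part of this arc between the cars $i$ and $i+1$. Sliding along the skeleton carries these generators to themselves. By Lemma \ref{lem:pass}, the braid of the convoy is then $c_{L_1}^{\epsilon_1}\cdots c_{L_r}^{\epsilon_r}$ times the braid of the skeleton, that is, $\gamma$. We may add any number of teeth to a returning half, so the degree can be any large integer $N$.

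Now let $\gamma\in B_n$ be arbitrary. Take $n-1$ fixed points with standard loops $a_1,\dots,a_{n-1}$ based at one more point $x$. Consider the disk covering in which $a_i$ acts as the transposition $(i\ \ i+1)$. On the $n$ preimages of $x$, the loop $a_i$ lifts to $\sigma_i$. Replacing each $\sigma_i$ by $a_i$ in a word for $\gamma$, we get a pure braid that has $\gamma$ as a direct descendant. The first case applies to this pure braid.
\end{proof}

\section{Descendants of a braid of positive entropy}\label{sec:entropy}

A \emph{multitwist} is a product of powers of Dehn twists along disjoint curves in $D-P$, the boundary being allowed. Multitwists have zero entropy.

\begin{defn}
A pure braid is \emph{tame} if none of its pure descendants has three strands whose three linking numbers are pairwise different.
\end{defn}

\begin{prop}\label{prop:tame}
Every tame braid is a multitwist.
\end{prop}

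It is known that the homology of finite coverings detects pseudo-Anosov mapping classes \cite{Hadari,Liu}. Those results do not control the genus of the covering, while we can only use disks. We postpone the proof to Subsection \ref{sec:tame}.

\subsection{Proof of Theorem \ref{thm:belyi}}\label{sec:steps}

We show in four steps that $ab^{-1}$ is a descendant of $\beta$.

\subsubsection*{Step 1. Three different linking numbers}
A pure power of $\beta$ has positive entropy, so it is not tame. Hence $\beta$ has a pure descendant $\beta_1\in B_3$ with three different linking numbers. Taking mirror images is compatible with descendants, and the mirror image of $ab^{-1}$ is conjugate to $ab^{-1}$. So we may assume that the middle one of the three numbers is at most $0$.

Write $\beta_1=\Delta^{2f}w$, where $w$ is a word in $a$ and $b$ with exponent sums $m$ and $n$. The linking numbers are $f$, $f+m$ and $f+n$. Conjugation permutes the three pairs of strands arbitrarily, so we can arrange that
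\[
0<m<n,\qquad f\leq -m .
\]

\subsubsection*{Step 2. Simplify the loop}
In the periodic word $\cdots www\cdots$, the \emph{height} of a letter is the exponent sum of $a$ up to that letter, counted from a fixed origin. Let $E_h$ be the sum of the exponents of the letters $b$ of height $h$. This is a finite sum, $E_{h+m}=E_h$, and $E_1+\dots+E_m=n>m$. So some $E_h$ equals a number $E\geq2$.

Take $N$ large, $k=mN$, and $h$ near $k/2$ with $E_h=E$. We have
\[
w^N=\Bigl(\prod_j a^{h_j}b^{\pm1}a^{-h_j}\Bigr)a^k ,
\]
where the heights $h_j$ are at a distance from $[0,k]$ that is bounded independently of $N$. So $h_j\equiv h \pmod k$ only when $h_j=h$, and the exponents of these terms add up to $E$.

In the $k$-fold cyclic covering at $p_a$, keep the preimage of $p_a$, the $h$-th preimage of $p_b$, and the base lift of $x$. The loop $w^N$ lifts to a closed loop, which is conjugate to $ab^E$ in this sub-braid. Since $\beta_1^k=\Delta^{2fk}(w^N)^m$, we get the descendant
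\[
\beta_2=\Delta^{2f}(ab^E)^m .
\]

\subsubsection*{Step 3. Adjust the number of full twists}
We build a disk covering of degree $d=|f|E$. Start with $mE$ sheets permuted cyclically by $a$. If $|f|>m$, attach to one of them a cycle of $b$ of length $E$. To one of the new sheets attach a cycle of $a$, whose length makes the total number of sheets equal to $d$. This is possible because $d-mE\geq E$.

The element $b^E$ fixes every sheet. So the lift of $(ab^E)^{mE}$ that starts on the first cycle goes once around that cycle and closes up. Keep this lift of $x$, the preimage of $p_a$ at the center of the cycle, and an unramified preimage of $p_b$ in one of its sheets. In this sub-braid the loop is conjugate to $ab^E$. Since $\beta_2^E=\Delta^{-2d}(ab^E)^{mE}$, we get the descendant
\[
\beta_3=\Delta^{-2}ab^E .
\]

\subsubsection*{Step 4. Change the moving strand}
Put $c=\sigma_2^{-1}\sigma_1^2\sigma_2$. Then $\Delta^2=abc$, so $\beta_3=c^{-1}b^{E-1}$. Conjugation by $\sigma_1\sigma_2$ sends $a$ to $b$ and $b$ to $c$. Hence $\beta_3$ is conjugate to $a^{E-1}b^{-1}$. In the $(E-1)$-fold cyclic covering at $p_a$ this loop lifts to a closed loop. Keeping only the two marked points that it encircles, we get $ab^{-1}$.

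\subsubsection*{Final argument}
By Proposition \ref{prop:gears} every braid is a descendant of $ab^{-1}$, and hence of $\beta$. \qed

\subsection{Proof of Proposition \ref{prop:tame}}\label{sec:tame}

All braids in this subsection are pure. Pure descendants of a tame braid are tame. If $\beta$ is tame then so is $\Delta^{2f}\beta$. Indeed, after passing to a power, the lifts of the two braids differ by full twists, which add a constant to all the linking numbers.

\subsubsection{The linking graph}

The \emph{linking graph} of a braid has the strands as vertices, and an edge for each pair with nonzero linking number.

A multitwist with at least two strands is, in a unique way, the product of $\Delta^{2f}$ and nonzero powers of twists along disjoint, non-isotopic curves, each enclosing at least two but not all of the marked points. We call $f$ its \emph{boundary exponent}. Its \emph{blocks} are the disks bounded by the outermost curves, and the marked points outside these disks. There are at least two blocks, and strands in different blocks have linking number $f$. So the linking graph is connected if $f\neq0$. Applying this inside each block, we see that for $f=0$ the components of the linking graph are the blocks.

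\begin{lem}\label{lem:path}
The linking graph of a tame braid has no induced path with four vertices.
\end{lem}

\begin{proof}
Suppose that the strands $z_1,z_2,z_3,z_4$ form such a path. By tameness its three edges have the same linking number $m\neq0$. Hold $z_2$ at $0$, and put $k=\kappa|m|$ with $\kappa$ large. Lift the $k$-th power of the braid to the $k$-fold cyclic covering at $z_2$. For $i=1,3,4$ let $u_i(t)$, $0\leq t\leq k$, be a continuous $k$-th root of $z_i(t)$. With $\omega=e^{2\pi i m/k}$ we have
\[
u_1(t+1)=\omega u_1(t),\qquad u_3(t+1)=\omega u_3(t),\qquad u_4(t+1)=u_4(t).
\]
Also, since $\prod_{\zeta^k=1}(u_i-\zeta u_j)=z_i-z_j$,
\begin{equation}\label{eq:transfer}
\sum_{\zeta^k=1}\lk(u_i,\zeta u_j)=k\lk(z_i,z_j).
\end{equation}

The function $u_1-\zeta u_3$ is multiplied by $\omega$ in each unit of time, so $\lk(u_1,\zeta u_3)\equiv m \pmod k$. By \eqref{eq:transfer} these numbers add up to $0$, so they are not all equal to $m$. Changing the root $u_3$, we may assume that $|\lk(u_1,u_3)|\geq k-|m|$.

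Let $i$ be $1$ or $3$. A shift of time shows that $\lk(u_i,\zeta u_4)$ does not change when $\zeta$ is multiplied by $\omega$, which is a primitive $\kappa$-th root of unity. So $\kappa\lk(u_i,\zeta u_4)$ is the winding number of $u_i^\kappa-(\zeta u_4)^\kappa$ over $[0,k]$. This function is the difference of an $|m|$-th root of $z_i$ and an $|m|$-th root of $z_4$. It has period $1$, and it belongs to a finite set that does not depend on $\kappa$. Hence $\lk(u_i,\zeta u_4)$ is bounded independently of $\kappa$.

By \eqref{eq:transfer}, the sum of $\lk(u_i,\zeta u_4)$ over $\zeta$ is $0$ for $i=1$ and $km$ for $i=3$. So the two values differ for some $\zeta$. For large $\kappa$ both differ from $\lk(u_1,u_3)$, and the strands $u_1,u_3,\zeta u_4$ contradict tameness.
\end{proof}

The next lemma is now an instance of a known fact on edge-colored complete graphs \cite{BD}. We include the short proof.

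\begin{lem}\label{lem:disconnected}
If $\beta$ is tame and has at least two strands, then the linking graph of $\Delta^{2f}\beta$ is disconnected for some $f$.
\end{lem}

\begin{proof}
This is clear for two strands. In general, remove a strand $v$. By induction, after multiplying by full twists, the rest of the graph has components $V_1,\dots,V_r$ with $r\geq2$. We are done unless $v$ has a neighbor in every $V_i$.

In that case $v$ is adjacent to every strand. Otherwise some $V_i$ contains an edge $u'u$ with $u$ adjacent to $v$ and $u'$ not. With a neighbor $u''$ of $v$ in another component we get an induced path $u',u,v,u''$, contradicting Lemma \ref{lem:path}.

For $u$ and $u''$ in different components, tameness now gives $\lk(v,u)=\lk(v,u'')$. So $v$ has the same linking number with all the other strands, and a power of $\Delta^2$ isolates it.
\end{proof}

The \emph{width} of $\beta$ is the minimum, over all $f$, of the size of the largest component of the linking graph of $\Delta^{2f}\beta$. It does not increase on passing to a sub-braid. By Lemma \ref{lem:disconnected}, a tame braid with $n\geq2$ strands has width less than $n$.

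\subsubsection{Pockets}

Choose a strand $x$. A system of \emph{pockets} is a family of disjoint disks $D_1,\dots,D_r$, each cut off from $D$ by one arc, that contain all the marked points except $x$. The group $F$ of loops at $x$ is the free product $F_1*\dots*F_r$, where $F_i$ consists of the excursions into $D_i$.

Suppose that the sub-braid without $x$ is represented by a homeomorphism $\tau$ supported in the pockets. This holds when that sub-braid is a multitwist with disconnected linking graph, if we take one pocket for each block. Then $\beta=w\tau$ with $w\in F$, and conjugation by $\tau$ preserves each $F_i$. After conjugating $\beta$ we can write
\begin{equation}\label{eq:form}
\beta=g_1g_2\cdots g_s\,\tau ,
\end{equation}
where each \emph{syllable} $g_i$ is a nontrivial element of one factor. Moreover, if $s\geq2$, we can make cyclically consecutive syllables lie in different factors. We call \eqref{eq:form} a \emph{reduced form} of \emph{length} $s$. The linking number of $x$ with a strand is the exponent sum of that strand in $w$.

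We need a version for disk coverings of M. Hall's theorem \cite{Hall}.

\begin{lem}\label{lem:hall}
Let $F_1\subset F$ be generated by some of the standard generators, and let $U\subset F-F_1$ be finite. There is a disk covering with a sheet that is fixed by $F_1$ and by no element of $U$.
\end{lem}

\begin{proof}
Let $q$ be larger than the word length of every element of $U$. Consider the quotient $\Z/q*\dots*\Z/q$ of $F$ by the $q$-th powers of the generators $a_i$. Let $\Omega$ consist of $1$ and the elements with at most $q$ syllables that do not begin with a generator of $F_1$.

Let $a_i$ act by right multiplication on each coset of $\langle a_i\rangle$ contained in $\Omega$, and fix the rest of $\Omega$. The graph of sheets and cycles is a subtree of the Bass--Serre tree with some leaves added, so this is a disk covering. The sheet $1$ is fixed by $F_1$. An element of $U$ can be written as $u'u''$, with $u'\in F_1$ and with $u''\neq1$ not beginning with a generator of $F_1$. It sends $1$ to the image of $u''$, which is not $1$.
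\end{proof}

\subsubsection{Isolating an excursion}

The next lemma is the main point. We slow down $x$ so that it seldom visits a given pocket. The twisting that takes place between two visits then prevents them from cancelling.

\begin{lem}\label{lem:isolate}
Let $\beta$ be in reduced form \eqref{eq:form}. Let $C$ be the set of marked points of $D_1$, with $|C|\geq 2$, and let $\rho\in F_1$ be the loop around all of $C$. Suppose that
\begin{enumerate}
\item $\tau$ restricts on $D_1$ to a multitwist with boundary exponent $\lambda\neq0$;
\item $x$ has linking number $m\neq0$ with a strand $y$ outside $D_1$;
\item some syllable is in $F_1-\langle\rho\rangle$.
\end{enumerate}
Then $\beta$ has a pure descendant with $|C|+1$ strands that is not a multitwist.
\end{lem}

\begin{proof}
By (2) and (3) we have $s\geq2$. After conjugation we may assume that the syllable in (3) is $g_1$. Define $g_i$ and $u_i$ for all $i\in\Z$ by
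\[
g_{i+s}=\tau g_i\tau^{-1},\qquad u_1=1,\qquad u_{i+1}=u_ig_i .
\]
Then $\beta^N=u_{Ns+1}\tau^N$ and $u_{i+Ns}=u_{Ns+1}\,\tau^Nu_i\tau^{-N}$. Let $h:F\to\Z$ be the exponent sum of $y$. Since $h(u_{i+s})=h(u_i)+m$, the set
\[
J=\{i\in\Z:\ g_i\in F_1,\ h(u_i)=0\}
\]
is finite, and it contains $1$. Consecutive $g_i$ lie in different factors, so $u_i\notin F_1$ for $i\in J-\{1\}$. Let $B\subset F_1$ be the finite set of products, in increasing order, of subfamilies of $\{g_i\}_{i\in J}$. Let $K$ bound the word lengths of the elements of $B$.

\smallskip
\emph{The covering.} Let $\kappa$ be large; its size will depend only on $J$ and $B$. Take the $\kappa|m|$-fold cyclic covering at $y$. The pocket $D_1$ lifts homeomorphically to a pocket, and the $u_i$ with $i\in J$ lift to loops. Apply Lemma \ref{lem:hall} in this covering disk. The composition is a disk covering with a lift $\tilde x$ of $x$ whose stabilizer $F'$ satisfies
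\[
F_1\subset F'\subset h^{-1}(\kappa m\Z),\qquad u_i\notin F'\quad\text{for } i\in J-\{1\}.
\]
Choose $N=\kappa t$ such that $\tau^N$ lifts and $u_{Ns+1}\in F'$. The lift of $\tau^N$ fixes the preimage of the region outside the pockets, because each component of this preimage meets the boundary. In particular $\tau^N$ normalizes $F'$.

Since $F_1\subset F'$, the pocket $D_1$ has a homeomorphic lift next to $\tilde x$. The syllable $g_i$ is an excursion of $\tilde x$ into this lift exactly when $i$ belongs to
\[
I=\{i\in\Z:\ g_i\in F_1,\ u_i\in F'\}.
\]
The set $I$ has period $Ns$, is contained in $J+\kappa s\Z$, and meets $J$ only in $1$.

Keep $\tilde x$ and the marked points of the lifted pocket, which we call $x$ and $C$ again. From now on $\tau$ denotes its restriction to $D_1$. The resulting sub-braid is the product of the $g_i$ with $i\in I\cap[1,Ns]$, followed by $\tau^N$. When $\kappa s$ exceeds the diameter of $J$, it is conjugate to
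\[
\beta'=b_0\tau^\kappa\,b_1\tau^\kappa\cdots b_{t-1}\tau^\kappa,\qquad b_j\in B,\quad b_0=g_1 .
\]
We suppose that $\beta'$ is a multitwist, with boundary exponent $f$, and derive a contradiction.

\smallskip
\emph{The blocks of $\beta'$.} For $p\in C$ and $\kappa>K$ we have $|\lk(x,p)|\leq Kt<N|\lambda|$. Suppose that $C$ meets two blocks of $\beta'$. Forgetting $x$ then shows that $f=N\lambda$. But some $p\in C$ is not in the block of $x$, so $\lk(x,p)=N\lambda$, which is impossible.

So the blocks are $x$ and a disk containing $C$, and $|f|=|\lk(x,p)|<N|\lambda|$. Conjugating by an element of $F_1$, we can move this disk to the standard one inside the pocket. Let $T$ be the twist along its boundary, so that $\Delta^2=\rho T$. The braid is now $\rho^f$ times a homeomorphism supported in the pocket, and forgetting $x$ identifies that homeomorphism with $\tau^N$. Thus $\beta'$ is conjugate to $\rho^f\tau^N$ by an element of $F_1$.

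\smallskip
\emph{The action at infinity.} Give the punctured pocket a hyperbolic metric of finite area. The group generated by $F_1$ and $\tau$ acts on $F_1$ by conjugation, and hence on the circle at infinity $\R\cup\{\infty\}$, preserving orientation. Choose the coordinate so that $\rho$ is the translation by $1$. The stabilizer of $\infty$ in $F_1$ is $\langle\rho\rangle$.

The abelian group $H=\langle\rho,\tau\rangle$ acts on $\R$, and the translation number is a homomorphism on it. Since $\rho T$ is central, $T$ acts as $\rho^{-1}$. The multitwist $T^{-\lambda}\tau$ commutes with a loop around one of its blocks, so it has a fixed point in $\R$. Hence $\tau$ has translation number $-\lambda$. The element $\rho^f\tau^N$ has translation number $f-N\lambda\neq0$, so its only fixed point is $\infty$. We finish by showing that $\beta'$ has two fixed points.

Let $B'=B-\langle\rho\rangle$, which contains $b_0$. Choose a compact interval $Y\subset\R$ and a closed arc $Z$ around $\infty$, disjoint from $Y$, such that $b^{\pm1}(Z)\subset Y$ for all $b\in B'$. Grouping factors, $\beta'$ is conjugate to
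\[
\beta''=h_1b'_1\cdots h_lb'_l,\qquad l\geq1,\quad b'_j\in B',
\]
where each $h_j$ has the form $\rho^e\tau^{\kappa v}$ with $v\geq1$ and $|e|\leq Kv$. The translation number of $h_j$ is at least $\kappa-K$ in absolute value. For large $\kappa$ we therefore have $h_j^{\pm1}(Y)\subset Z$. Then $\beta''$ maps $Z$ into $Z$, and its inverse maps $Y$ into $Y$. So it has a fixed point in each of them.
\end{proof}

\subsubsection{Choosing a smallest counterexample}

Suppose that Proposition \ref{prop:tame} fails, and let $M\geq 1$ be the least width of a tame braid that is not a multitwist. By Lemma \ref{lem:disconnected},
\begin{equation}\label{eq:small}
\text{every tame braid with at most $M$ strands is a multitwist.}
\end{equation}
Call a tame braid in reduced form \emph{admissible} if its length is at least $2$ and the following hold.
\begin{itemize}
\item The component of $x$ in the linking graph is $\{x\}\cup C$, with $|C|=M-1$.
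\item If $C$ is not empty, it is the set of marked points of one pocket, on which $\tau$ is a multitwist with connected linking graph.
\item Every other pocket contains one marked point.
\end{itemize}

We claim that an admissible braid exists. Among the tame braids of width $M$ that are not multitwists, take $\beta$ with the fewest strands. It has at least three strands, and all its proper sub-braids are multitwists. Multiply it by full twists so that the largest component of its linking graph has $M$ strands. This graph is disconnected.

Suppose that two components $C_1$ and $C_2$ have at least two strands each. Choose $x\in C_2$, and write $\beta$ in reduced form with one pocket $D_1$ for $C_1$. If every syllable in $F_1$ is a power of $\rho$, then $\beta$ preserves a disk containing exactly $C_1$. The braid inside this disk is a multitwist, and so is the braid obtained by keeping only one strand of $C_1$. Hence $\beta$ is a multitwist, which is false. So Lemma \ref{lem:isolate} applies. It gives a tame braid with $|C_1|+1$ strands that is not a multitwist. This braid has width at most $M$ and fewer strands than $\beta$, a contradiction.

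So all the components but one are single strands. In a component with $M$ strands choose $x$ whose removal leaves a connected or empty set $C$; a leaf of a spanning tree will do. The sub-braid without $x$ is a multitwist with disconnected linking graph. Write $\beta$ in reduced form, with one pocket for each block.

If the length were at most $1$, the linking numbers of $x$ would force $w$ to be trivial or to lie in the factor of $C$. Then $\beta$ would be supported in a disk containing only $\{x\}\cup C$, and it would be a multitwist by \eqref{eq:small}. So $\beta$ is admissible.

\subsubsection{Shortening an admissible braid}

We finish with a tower argument: from any admissible braid $\beta=w\tau$ we construct one of smaller length. This is absurd, and so it proves the proposition.

As the length is at least $2$, some syllable lies in a pocket with a single marked point $y\notin C$. Since $\lk(x,y)=0$, at least two syllables lie in this pocket. Hence at least two lie in other pockets.

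Take the $k$-fold cyclic covering at $y$, with $k$ large. The braid $\beta$ lifts to a pure braid, and we forget the preimage of $y$. Every other pocket has $k$ copies, indexed by a height in $\Z/k$, and $\tau$ lifts to the product of its copies.

\smallskip
\emph{The linking graph of the lift.} This graph is invariant under the deck group. There is $R$, independent of $k$, such that adjacent strands have heights at distance at most $R$. By Lemma \ref{lem:path} each component has diameter at most $2$, so the heights in a component are at distance at most $2R$.

If a component contained two lifts of the same strand, it would be invariant under a nontrivial deck transformation. It would then contain heights at distance at least $k/3$. So for $k>6R$ each component contains at most one lift of each strand.

Fix a lift $\tilde x$ of $x$. Its linking numbers with the lifts of a strand $p\neq x,y$ add up to $\lk(x,p)$, and at most one of them is nonzero. So $\tilde x$ links no lift of a strand outside $\{x\}\cup C$. If $C$ is not empty, $\tilde x$ links some copy $C_0$ of $C$. It links no other copy, because the copies are connected.

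\smallskip
\emph{The new reduced form.} Forget the other lifts of $x$. The loop of $\tilde x$ is obtained from $w$ by deleting the syllables at $y$, and placing each remaining syllable in the copy given by its height. Two cyclically consecutive syllables of the new word either come from different pockets, or were separated by a nonzero power of the loop around $y$. In the second case they lie in different copies, since $k$ is large. So we have a reduced form whose length is at least $2$ and smaller than before.

If $|C|\leq1$, this braid is admissible. Otherwise, consider a copy of $C$ different from $C_0$. Conditions (1) and (2) of Lemma \ref{lem:isolate} hold for its pocket. The conclusion of that lemma would give a tame braid with $|C|+1=M$ strands that is not a multitwist, contradicting \eqref{eq:small}. So every syllable in this pocket is a nonzero power of its loop $\rho$.

Forget all the marked points but one in each such pocket. The syllables remain nontrivial, so the form remains reduced and keeps its length. The resulting braid is admissible and shorter than $\beta$. \qed

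\section{Universal knots and links without an axis}\label{sec:examples}

\subsection{Proof of Corollary \ref{cor:pretzel}}

We find a direct descendant of $(\sigma_1\sigma_2)^4\sigma_1^{6s}$ whose closure is a hyperbolic braided link. The corollary then follows from Theorem \ref{thm:main} and Lemma \ref{lem:transfer}.

\subsubsection*{Step 1. Lift the braid}
Use the disk covering $\phi(z)=z^4-4z$. Its critical values are the vertices of an equilateral triangle. The braid $\sigma_1\sigma_2$ is the rotation of this triangle by $2\pi/3$, and $\sigma_1$ is the half-twist along a side.

The covering commutes with this rotation, so the preimage of the triangle is a central triangle with another triangle attached at each vertex. We keep the six free vertices of the outer triangles. We regard them as the vertices of a regular hexagon, numbered cyclically so that the outer triangles contain $\{1,2\}$, $\{3,4\}$ and $\{5,6\}$.

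The monic polynomials $e^{4i\theta}\phi(e^{-i\theta}z)$, for $0\leq\theta\leq2\pi/3$, form a loop. Their critical values trace $(\sigma_1\sigma_2)^4$, while the preimages rotate by $2\pi/3$. So $(\sigma_1\sigma_2)^4$ lifts to this rotation.

With a suitable numbering, the preimage of the chosen side has two components. One is the side $[1,2]$, of degree $1$. The other has degree $3$, and runs from $3$ to $6$ along one side of each of the other three triangles. The $6s$-th power of a half-twist lifts to the $(6s/e)$-th power along a component of degree $e$ (see \cite[Section 3]{RV}).

In the notation of \cite{BKL}, the rotation of the hexagon by one step is $\delta=\sigma_5\sigma_4\sigma_3\sigma_2\sigma_1$. The half-twist along the chord $[3,6]$ is $\sigma_5\sigma_4\sigma_3\sigma_4^{-1}\sigma_5^{-1}$. So we obtain the direct descendant
\[
\sigma_1^{6s}\,(\sigma_5\sigma_4\sigma_3^{2s}\sigma_4^{-1}\sigma_5^{-1})\,\delta^2
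=\sigma_1^{6s}\,\sigma_5\sigma_4\sigma_3^{2s+1}\sigma_2\sigma_1\,\sigma_5\sigma_4\sigma_3\sigma_2\sigma_1 .
\]

\subsubsection*{Step 2. Destabilize}
Bring the two letters $\sigma_5$ together, use $\sigma_5\sigma_4\sigma_5=\sigma_4\sigma_5\sigma_4$, and remove $\sigma_5$ by a positive destabilization. After conjugation we get
\[
\sigma_4^2\sigma_3^{2s+1}\sigma_4\,(\sigma_2\sigma_1\sigma_3\sigma_2)\,\sigma_1^{6s+1}
=\sigma_4^2\sigma_3^{2s+1}\sigma_4\sigma_3^{6s+1}\,\sigma_2\sigma_1\sigma_3\sigma_2 .
\]
Now remove $\sigma_1$, use $\sigma_2\sigma_3\sigma_2=\sigma_3\sigma_2\sigma_3$, and remove $\sigma_2$. After renumbering we are left with the $3$-braid $\sigma_2^2\sigma_1^{2s+1}\sigma_2\sigma_1^{6s+3}$. It is conjugate to
\[
\eta=\sigma_1^{6s+2}\sigma_2^2\sigma_1^{2s}\,\Delta,\qquad \Delta=\sigma_1\sigma_2\sigma_1 .
\]
None of these moves changes the transverse type of the closure.

\subsubsection*{Step 3. Find an axis}
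Hold the middle strand of $\eta$ at $0$. Each factor $\sigma_1^2$ or $\sigma_2^2$ can be performed by an outer strand moving radially and counterclockwise around $0$. The factor $\Delta$ is the rotation by $\pi$, and we spread it over the whole time interval. Then both outer strands have strictly increasing argument.

So $\hat\eta$ consists of the circle $\{z_2=0\}$ and a curve on which $d\theta_1>0$ and $d\theta_2>0$. This link is transverse to $\xs$. The contactomorphism that exchanges $z_1$ and $z_2$ takes it to a braided link.

\subsubsection*{Step 4. Check hyperbolicity}
By \cite[Section 5]{FKP}, a closed $3$-braid is hyperbolic if and only if the braid is generic and is not conjugate to any $\sigma_1^p\sigma_2^q$. Generic means that its image in $SL_2(\Z)$ has trace of absolute value greater than $2$.

The trace of $\sigma_1^i\sigma_2^j\sigma_1^l\Delta$ is $ijl-i-j-l$, so the trace of $\eta$ is $24s^2-4>2$. The link $\hat\eta$ has two unknotted components with linking number $4s+3$. If $\eta$ were conjugate to $\sigma_1^p\sigma_2^q$, the exponents would thus be $\pm1$ and $8s+6$. The trace $2-pq$ would then be at most $8s+8$, which is less than $24s^2-4$. So $\hat\eta$ is hyperbolic. \qed

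\subsection{Proof of Corollary \ref{cor:powers}}

By Theorem \ref{thm:main} and \cite{Bennequin}, there is a braid $\gamma$ whose closure is a universal transverse link. Let $N_0$ be given by Proposition \ref{prop:gears} for $\gamma$. By Subsection \ref{sec:steps}, $ab^{-1}$ is a direct descendant of $\beta^{N_1}$ for some $N_1$. Then $(ab^{-1})^N$ is a direct descendant of $\beta^{N_1N}$, and so is $\gamma$ when $N\geq N_0$. By Lemma \ref{lem:transfer} we can take $k_0=N_0N_1$. \qed

\subsection{Proof of Corollary \ref{cor:spherical}}

Let $L$ be such a link. By the orbifold theorem \cite{BLP}, the orbifold with cone angle $\pi$ along $L$ is spherical. Its universal covering is a map $S^3\to S^3$ branched along $L$, and the preimage $\tilde L$ is a union of disjoint great circles.

As in the work of G. Walsh \cite{Walsh}, take one of these circles as an axis. Each of the others crosses every hemisphere bounded by the axis once, transversely. So $\tilde L$ is a braided link. Its complement is hyperbolic, being a finite covering of the complement of $L$. By Theorem \ref{thm:main} the link $\tilde L$ is universal, and composing coverings shows that $L$ is universal. \qed

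\end{document}
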